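\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Singular set and integrability of stable solutions]
{The singular set in dimension ten and the endpoint integrability in higher
dimensions for stable solutions to semilinear equations}
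\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stable solutions, singular set, weak Lebesgue spaces, Morrey spaces}
\subjclass[2020]{35J61, 35B65, 35B35}

\begin{abstract}
In dimensions $n\geq10$, stable solutions of $-\Delta u=f(u)$ may be unbounded,
and their gradient belongs to a Morrey space. Cabr\'e and Charro showed that a
Morrey bound allows a function to concentrate on large fractal sets. We prove
that stability forbids this, whatever the growth of $f$. For $n=10$, the
singular set of every extremal solution has Hausdorff dimension zero. For
$n\geq11$ and arbitrary $f$, stable solutions satisfy an interior bound in weak
$L^q$ with $q=2n/(n-4-2\sqrt{n-1})$. For $n\geq26$ and $f\geq0$, their gradient
is bounded in weak $L^p$ with $p=2n/(n-2-2\sqrt{n-1})$. The three results are
optimal. The last two come from a test function with arbitrarily many poles,
and the first from a wave equation hidden in the stability inequality.
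\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the following question: \emph{On how large a set can a
stable solution of a semilinear elliptic equation be large, if nothing is known
about the growth of the nonlinearity?}

To be precise, let $f\in C^1(\R)$ and let $\Omega\subset\R^n$ be open. A
\emph{stable solution} in $\Omega$ is a function $u\in C^2(\Omega)$ such that
$-\Delta u=f(u)$ and
\[
\cQ(\xi):=\int_\Omega\big(|\nabla\xi|^2-f'(u)\xi^2\big)\,dx\geq0
\]
for all Lipschitz functions $\xi$ with compact support in $\Omega$. The main
examples come from the problem
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
where $\Omega$ is a smooth bounded domain and
\begin{equation}\label{hyp.f}
f\in C^1\text{ is positive and nondecreasing, and }\lim_{t\to+\infty}f(t)/t=+\infty .
\end{equation}
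For $\lambda$ in a maximal interval $(0,\lambda^\star)$, monotone iteration
starting from $0$ gives the minimal solution $u_\lambda$ of \eqref{gelfand},
which is stable. As $\lambda\uparrow\lambda^\star<\infty$, these solutions
increase pointwise to the \emph{extremal solution} $u^\star\in L^1(\Omega)$; see
\cite{CabreCapella,Dupaigne}. Its \emph{singular set} is the set of points of
$\Omega$ having no neighborhood in which $u^\star$ is bounded.

Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved that the singular set
is empty if $n\leq9$. For $n\geq10$ we write
\[
\gamma:=\sqrt{n-1}\qquad\text{and}\qquad\sigma:=n-4-2\gamma=(\gamma+1)(\gamma-3).
\]
Thus $\sigma=0$ if $n=10$, and $\sigma>0$ if $n\geq11$. The basic estimates in
these dimensions are the following. The first is due to Peng, Zhang, and Zhou,
and is the endpoint version of a result of \cite{CFRS}.

\begin{theorem}[{\cite[Lemma 1.7]{PZZ}, \cite[Theorem 1.2]{CFRS}}]\label{thm.known}
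Let $n\geq10$ and let $u$ be a stable solution in $B_R(y)\subset\R^n$. Then
\begin{equation}\label{morrey}
\int_{B_r(y)}|\nabla u|^2\,dx\leq C_0\Big(\frac rR\Big)^{2+2\gamma}
\int_{B_R(y)}|\nabla u|^2\,dx\qquad\text{for }0<r\leq R.
\end{equation}
If $f\geq0$ and $B_R(y)=B_1$, then also
\begin{equation}\label{energy}
\|\nabla u\|_{L^2(B_{1/2})}\leq C\|u\|_{L^1(B_1)}.
\end{equation}
The constants $C_0$ and $C$ depend only on $n$.
\end{theorem}

Estimate \eqref{morrey} says that $\nabla u$ lies locally in the Morrey space
$M^{2,\sigma+2}$. When $n\geq11$, the embedding of Adams \cite{Adams} then gives
$u\in L^q_{\rm loc}$ for $q=2(\sigma+2)/\sigma$. Radial stable solutions are far
better. Set
\[
q_n:=\frac{2n}{\sigma}\qquad\text{and}\qquad p_n:=\frac{2n}{\sigma+2}.
\]
In the radial case, Cabr\'e and Capella \cite{CabreCapella} bounded $u$ in $L^q$
for $q<q_n$ and, if $f\geq0$, $\nabla u$ in $L^p$ for $p<p_n$. Villegas
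\cite{Villegas} found the sharp pointwise bounds. For $n=11$, the exponent given
by the embedding is about $7.9$, whereas $q_{11}\approx32.6$.

Cabr\'e and Charro \cite{CabreCharro} showed that no better embedding can close
this gap. Their counterexample blows up along a set of dimension $2+2\gamma$,
which is a fractal in general. Whether a stable solution can behave in this way
was left open in \cite{CFRS}; see also \cite[Section 6]{CMS}.

Our first result shows that it cannot. Recall that
$\|g\|_{L^{q,\infty}(D)}=\sup_{t>0}t\,|\{x\in D:|g|>t\}|^{1/q}$.

\begin{theorem}\label{thm.weak}
Let $u$ be a stable solution in $B_1\subset\R^n$.
\begin{enumerate}
\item[(a)] If $n\geq11$, then for every $f\in C^1(\R)$,
\[
\|u\|_{L^{q_n,\infty}(B_{1/2})}\leq C\|u\|_{W^{1,2}(B_1)}.
\]
\item[(b)] If $n\geq26$ and $f\geq0$, then
\[
\|\nabla u\|_{L^{p_n,\infty}(B_{1/2})}\leq C\|u\|_{W^{1,2}(B_1)}.
\]
\end{enumerate}
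Here $C$ depends only on $n$. When $f\geq0$, the norm on the right-hand sides
can be replaced by $\|u\|_{L^1(B_1)}$.
\end{theorem}

\begin{remark}
By lower semicontinuity, these interior bounds hold for extremal solutions. They
cannot be improved. Indeed, for $\Omega=B_1$ and $f(t)=(1+t)^{1+4/\sigma}$,
$t\geq0$, one has $u^\star=|x|^{-\sigma/2}-1$; see \cite{BV}. The distribution
functions of $u^\star$ and $|\nabla u^\star|$ decay exactly like $t^{-q_n}$ and
$t^{-p_n}$. Moreover, without a sign condition on $f$, the $W^{1,2}$ norm does
not control $\nabla u$ in $L^p$ for any $p>2$; see \cite[Theorem 1.3]{HZZ}.
\end{remark}

In a remark following \cite[Theorem 1.4]{HZZ}, Huang, Zhou, and Zou have
announced a forthcoming proof of the $L^q$ bound in the open range $q<q_n$. We
have not seen that proof. Their announcement does not include the endpoint in
(a), nor the gradient bound (b). For the gradient, the best exponent known to us
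when $f\geq0$ was $2+4/(\sigma+2)$, from \cite[Theorem 1.1]{HZZ}. This should be
compared with $p_n=2+(4+4\sqrt{n-1})/(\sigma+2)$.

Theorem \ref{thm.weak} is a consequence of an estimate for unions of balls. It
concerns the quantity of Sternberg and Zumbrun \cite{SZ},
\[
\cA:=\big(|D^2u|^2-\big|\nabla|\nabla u|\big|^2\big)^{1/2}\ \text{ where }\nabla u\neq0,
\qquad\cA:=0\ \text{ elsewhere},
\]
which controls the curvature of the level sets of $u$.

\begin{theorem}\label{thm.balls}
Let $n\geq11$. There exist $\ell>\gamma n/(\gamma+2)$ and $C$, depending only on
$n$, such that every stable solution in $B_1\subset\R^n$ satisfies
\begin{equation}\label{balls}
\int_{\bigcup_iB_{r_i}(x_i)}\cA^2\,dx\leq
C\Big(\sum_{i=1}^Nr_i^\ell\Big)^{2\gamma/\ell}\int_{B_1}|\nabla u|^2\,dx
\end{equation}
for all $N\geq1$, all points $x_i\in B_{1/2}$, and all radii $r_i\in(0,1/4]$. If
$n\geq26$, one can take $\ell=n-4$.
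\end{theorem}

For one ball, \eqref{balls} is a form of \eqref{morrey}. Adding $N$ such bounds
for balls of radius $r$ gives $Nr^{2\gamma}$, while \eqref{balls} gives
$N^{2\gamma/\ell}r^{2\gamma}$, with $2\gamma/\ell<1$. Hence the Morrey bound
cannot be nearly attained at many places at once.

Let us indicate where \eqref{balls} comes from. Estimate \eqref{morrey} is proved
with the test function $|x|^{-\gamma}\partial_ru$. We replace $|x|^{-\gamma}$ by
$U^{\gamma/\ell}$, where $U=\sum_ir_i^\ell|x-x_i|^{-\ell}$. The stability
inequality then contains the same terms as for one pole, plus terms measuring
the variance of the vectors $(x-x_i)/|x-x_i|^2$. Such variances are familiar from
multipolar Hardy inequalities \cite{CZ}. For $n\geq26$, the function
$U^{\gamma/\ell}|\nabla u|$ gives the right sign to all the terms. For
$11\leq n\leq25$ we put $\nabla u$ and the radial derivatives from all the poles
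into a single vector, and we test with its length. The gain produced by the
rotation of this vector compensates for the negative terms.

We turn to $n=10$, the first dimension in which singularities occur. Here
\eqref{morrey} gives $u\in{\rm BMO}_{\rm loc}$, but says little about the
singular set. For instance, $\log|(x_1,x_2,x_3)|$ has gradient in $M^{2,2}$ and
is infinite on a subspace of dimension $7$. We denote by
$\cH^d_\infty(F)=\inf\{\sum_i(\diam F_i)^d:F\subset\bigcup_iF_i\}$ the Hausdorff
content.

\begin{theorem}\label{thm.ten}
Let $n=10$.
\begin{enumerate}
\item[(a)] Let $u$ be a stable solution in $B_1$, with $f$ nonnegative and
nondecreasing. Then, for every $d>0$ and $t>0$,
\begin{equation}\label{content}
\cH^d_\infty\big(\{x\in B_{1/2}:|u(x)|>t\}\big)\leq\frac{C}{t}\,\|u\|_{L^1(B_1)},
\end{equation}
where $C$ depends only on $d$.
\item[(b)] For every smooth bounded domain $\Omega\subset\R^{10}$ and every $f$
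satisfying \eqref{hyp.f}, the singular set of the extremal solution has Hausdorff
dimension zero, if it is not empty.
\end{enumerate}
\end{theorem}

The set need not be empty, as $u^\star=-2\log|x|$ shows for $f(t)=e^t$ and
$\Omega=B_1$. For this nonlinearity, Wang \cite{Wang} proved that the singular
set has dimension at most $n-10$. General convex nonlinearities were studied
recently by Figalli and Franceschini \cite{FF}. They prove that the singular set
is $\cH^{n-2}$-null. Under further assumptions on $f$ at infinity, they obtain a
dimension bound which depends on $f$ and is sharp for the model nonlinearities.
For $n=10$, Theorem \ref{thm.ten} lowers the bound valid for all $f$ from $8$ to
$0$, and it does not require convexity.

Two natural problems are not solved here. We do not know whether the singular set
has dimension at most $n-10$ for every $f$ when $n\geq11$, nor whether Theorem
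\ref{thm.weak}(b) holds for $10\leq n\leq25$.

Section \ref{sec.poles} recalls some identities and contains the computation with
several poles. Theorem \ref{thm.ten} is proved in Section \ref{sec.ten}. In
Section \ref{sec.weak} we deduce Theorem \ref{thm.weak} from Theorem
\ref{thm.balls}. The latter is proved in Section \ref{sec.large} for $n\geq26$,
and in Section \ref{sec.general} in the remaining, more delicate, dimensions.

\medskip
\noindent{\bf Notation.}
We write $B_r=B_r(0)$, and $u_D=\fint_Du$ for the mean of $u$ in $D$. Unless
stated otherwise, $C$ depends only on $n$. We set $w=|\nabla u|$ and, where
$w\neq0$, $\nu=\nabla u/w$. For a vector or vector field $X$,
\[
X_\nu=X\cdot\nu,\qquad X_T=X-X_\nu\nu,\qquad\dv_TX=\dv X-\nu\cdot(DX)\nu .
\]
Expressions involving $\nu$ and having a factor $w$ are understood to vanish on
$\{w=0\}$. Matrices carry the Euclidean product $G:H=\sum G_{kj}H_{kj}$ and its
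norm, and $(X\otimes Y)_{kj}=X_kY_j$.

\section{On test functions with several poles}\label{sec.poles}

Let $u$ be a stable solution in $B_1$ and let $L=\Delta+f'(u)$. Then
$u\in W^{3,p}_{\rm loc}$ for all $p<\infty$. We have $L\partial_ku=0$, and
$L\phi_y=2\Delta u$ for $\phi_y:=(x-y)\cdot\nabla u$. Moreover,
$2\phi_y\Delta u=\dv\big(2\phi_y\nabla u-w^2(x-y)\big)+(n-2)w^2$. Hence, as in
\cite[Lemma 2.1]{CFRS}, for $\eta$ Lipschitz with compact support,
\begin{align}
\cQ(\eta\,\partial_ku)&=\int(\partial_ku)^2|\nabla\eta|^2,\label{Q.translation}\\
-\cQ(\eta\,\phi_y)&=\int\Big\{\big((n-2)\eta^2+(x-y)\cdot\nabla\eta^2\big)w^2
-2\phi_y\nabla u\cdot\nabla\eta^2-\phi_y^2|\nabla\eta|^2\Big\}.\label{Q.dilation}
\end{align}
We will also use the Sternberg--Zumbrun inequality \cite{SZ},
\cite[Lemma 2.3]{CFRS},
\begin{equation}\label{SZ}
\int\cA^2\eta^2\leq\int w^2|\nabla\eta|^2 .
\end{equation}
Finally, for a smooth vector field $X$, the field
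$w^2X_T=w^2X-(X\cdot\nabla u)\nabla u$ is $C^1$, and
\begin{equation}\label{divergence}
\dv(w^2X_T)=w^2\dv_TX+w\,(\nabla w-\Delta u\,\nu)\cdot X,
\qquad|\nabla w-\Delta u\,\nu|\leq\sqrt n\,\cA .
\end{equation}
To see the inequality, take an orthonormal basis whose last vector is $\nu$. In
this basis $\cA^2=\sum_{j<n}\sum_ku_{jk}^2$.

For the rest of this section, let $n\geq11$ and
\begin{equation}\label{def.s}
s:=\min\Big\{1,\frac{\gamma-3}2\Big\}\in(0,1].
\end{equation}
Fix $\ell>2\gamma$, points $x_1,\dots,x_N$, and positive numbers $r_1,\dots,r_N$.
Away from the poles $x_i$, define
\[
U=\sum_i\frac{r_i^\ell}{|x-x_i|^{\ell}},\qquad
\pi_i=\frac{r_i^\ell}{U|x-x_i|^{\ell}},\qquad
z_i=\frac{x-x_i}{|x-x_i|^2},\qquad\omega_i=\frac{z_i}{|z_i|}.
\]
Since $\sum_i\pi_i=1$, the expression $\av{g}:=\sum_i\pi_ig_i$ is an average. Let
$\bar z=\av z$ and $\delta_i=z_i-\bar z$, so that $\av\delta=0$. Differentiating,
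we find
\begin{equation}\label{derivatives}
\nabla\log U=-\ell\bar z,\qquad\nabla\log\pi_i=-\ell\delta_i,\qquad
D\bar z=\av{|z|^2I-2z\otimes z-\ell\,\delta\otimes\delta}.
\end{equation}
Where $w\neq0$, we set $c_i=\omega_i\cdot\nu$ and
$e_i=(\delta_i\cdot\omega_i)\nu-(\delta_i\cdot\nu)\omega_i$, as well as
\[
S_\nu=\av{\delta_\nu^2},\qquad S_T=\av{|\delta_T|^2},\qquad
S_c=\av{c^2|\delta|^2},\qquad J=2\av{c^2z\cdot\delta},
\]
\[
\cR=\min_{H\in\R^{n\times n}}\Big\{s|H|^2
+(1-s)\av{|H\omega+e-\tfrac\ell2c\,\delta|^2}\Big\}.
\]
Given $\beta\in[0,\gamma]$, let
\begin{equation}\label{parameters}
\mu=n-4-\ell,\qquad\chi=\ell-2\beta,\qquad b=\tfrac12(\beta+1)\chi,
\end{equation}
and
\begin{equation}\label{def.V}
\cV=2s\big\{\gamma^2S_\nu+(\mu+1)S_T\big\}
+(1-s)\Big\{\chi S_\nu+\mu S_T-\frac{\chi^2}4S_c-bJ\Big\}+\cR .
\end{equation}
Note that $\cV=0$ if there is only one pole.

\begin{lemma}\label{lem.poles}
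Let $\Theta=\psi(U)$, where $\psi$ is smooth and positive on $(0,\infty)$, and
assume that the function $\beta:=\ell\,U\psi'(U)/\psi(U)$ takes values in
$[0,\gamma]$. Then, for every nonnegative
$\zeta\in C^\infty_c(B_1\setminus\{x_1,\dots,x_N\})$,
\begin{equation}\label{poles}
\int\zeta^2\Theta^2w^2\big\{(\gamma-\beta)|\bar z|^2+\cV\big\}
\leq C\int\Theta^2w^2|\nabla\zeta|\big(|\nabla\zeta|+\zeta\av{|z|}\big),
\end{equation}
where $C$ depends only on $n$ and $\ell$.
\end{lemma}

\begin{proof}
Write $dm=\zeta^2\Theta^2w^2\,dx$, and let $\simeq$ denote equality up to terms
bounded by the right-hand side of \eqref{poles}. Note that
$\nabla\log\Theta=-\beta\bar z$. Consider the maps with values in $\R^{N+n}$
\[
Z=\Big(\big(\sqrt{(1-s)\pi_i}\;\omega_i\cdot\nabla u\big)_{i=1}^N,\
\sqrt s\,\nabla u\Big),\qquad\Xi=\zeta\Theta Z .
\]
The inequality $\cQ(|\Xi|)\geq0$ reads
\begin{equation}\label{vector}
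-\sum_{j=1}^{N+n}\cQ(\Xi_j)+\int\big(|\nabla\Xi|^2-\big|\nabla|\Xi|\big|^2\big)\leq0 .
\end{equation}

\medskip
\noindent{\it Part 1.}\quad We compute the sum in \eqref{vector}. By
\eqref{Q.translation}, its last $n$ terms contribute
\begin{equation}\label{piece1}
-\sum_{j>N}\cQ(\Xi_j)\simeq-s\int\beta^2|\bar z|^2\,dm .
\end{equation}
For $i\leq N$ we have $\Xi_i=\sqrt{1-s}\,\zeta\Theta\sqrt{\pi_i}\,|z_i|\,\phi_{x_i}$,
and
\[
g_i:=-\nabla\log\big(\Theta^2\pi_i|z_i|^2\big)
=2\beta\bar z+\ell\delta_i+2z_i=2(\beta+1)z_i+\chi\delta_i .
\]
Hence \eqref{Q.dilation} gives
\[
-\sum_{i\leq N}\cQ(\Xi_i)\simeq(1-s)\int
\av{(n-2)|z|^2-g\cdot z+2z_\nu g_\nu-\tfrac14c^2|g|^2}\,dm .
\]
Since $c|z|=z_\nu$ and $\av\delta=0$, the last integrand equals
\begin{equation}\label{piece2}
(\gamma^2-\beta^2)(\bar z_\nu^2+S_\nu)+(n-4-2\beta)|\bar z_T|^2
+\chi S_\nu+\mu S_T-\frac{\chi^2}4S_c-bJ .
\end{equation}

\medskip
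\noindent{\it Part 2.}\quad We bound from below the integral in \eqref{vector},
whose integrand is nonnegative. Where $\zeta w\neq0$, this integrand equals
$\zeta^2\Theta^2\sum_k|\partial_kZ-v_kZ|^2$, with $v=\nabla\log|Z|$. Set
\[
G=\frac1w\big(D^2u-v\otimes\nabla u\big),\qquad
G^0=\bar z_\nu I-\nu\otimes\bar z,\qquad H=G-G^0 .
\]
By \eqref{derivatives} and $D\omega_i=|z_i|(I-\omega_i\otimes\omega_i)$,
\[
\frac1{w^2}\sum_k|\partial_kZ-v_kZ|^2
=s|G|^2+(1-s)\av{\big|G\omega+|z|(\nu-c\,\omega)-\tfrac\ell2c\,\delta\big|^2}.
\]
Now $G^0\omega_i+|z_i|(\nu-c_i\omega_i)=e_i$ and $|G|^2=|H|^2+2G:G^0-|G^0|^2$.
Therefore
\begin{equation}\label{piece3}
\int\big(|\nabla\Xi|^2-\big|\nabla|\Xi|\big|^2\big)\geq
\int\big\{\cR+2s\,G:G^0-s|G^0|^2\big\}\,dm,
\end{equation}
where $|G^0|^2=\gamma^2\bar z_\nu^2+|\bar z_T|^2$. The terms containing $v$ cancel
in $G:G^0$, and we obtain $w^2G:G^0=-w(\nabla w-\Delta u\,\nu)\cdot\bar z$. Thus,
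multiplying the identity in \eqref{divergence} for $X=\bar z$ by
$\zeta^2\Theta^2$ and integrating by parts,
\[
\int G:G^0\,dm\simeq\int\big(\dv_T\bar z-2\beta|\bar z_T|^2\big)\,dm .
\]
By \eqref{derivatives},
$\dv_T\bar z=\gamma^2|\bar z|^2-2|\bar z_T|^2+\gamma^2S_\nu+(\mu+1)S_T$.

\medskip
\noindent{\it Part 3.}\quad We insert \eqref{piece1}--\eqref{piece3} in
\eqref{vector} and drop the term $(1-s)(\gamma^2-\beta^2)S_\nu\geq0$. It follows
that the right-hand side of \eqref{poles} bounds
\[
\int\big\{(\gamma^2-\beta^2)\bar z_\nu^2+T(\beta)|\bar z_T|^2+\cV\big\}\,dm,
\]
where $T(\beta)=(1-s)(n-4-2\beta)+s(2n-7-4\beta-\beta^2)$. We have $T'\leq-2$ and,
by \eqref{def.s}, $T(\gamma)=(\gamma+1)(\gamma-3-2s)\geq0$. Hence both $T(\beta)$
and $\gamma^2-\beta^2$ are at least $\gamma-\beta$.
\end{proof}

\section{The case $n=10$: Proof of Theorem \ref{thm.ten}}\label{sec.ten}

In this section $n=10$, and all nonlinearities are nonnegative and nondecreasing.
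The resulting class of stable solutions is invariant under translations,
dilations, addition of constants, and multiplication by positive constants. Let
\[
E(y,r)=r^{-8}\int_{B_r(y)}|\nabla u|^2\,dx .
\]
This quantity is invariant under dilations, and \eqref{morrey} becomes
\begin{equation}\label{almost.monotone}
E(y,r)\leq C_0E(y,R)\qquad\text{for }r\leq R.
\end{equation}
For a closed cube $Q$, let
\[
\cE(Q)=\sup\{E(y,r):y\in Q,\ 0<r\leq4\diam Q\}.
\]
It is understood that $u$ is a stable solution in a neighborhood of the closures
of all these balls. Clearly, $\cE(Q')\leq\cE(Q)$ if $Q'\subset Q$.

\begin{proposition}\label{prop.cubes}
There is a universal constant $N_0$ with the following property. If $M\geq2$ is
any integer and $Q$ is divided into $M^{10}$ equal cubes $Q'$, then
$\cE(Q')\leq\cE(Q)/4$ for all but at most $N_0$ of them.
\end{proposition}

The important point is that $N_0$ does not depend on $M$. We first deduce the
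theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{thm.ten}]
{\it Part (a).} Here the constants depend on $d$. Assume that
$\|u\|_{L^1(B_1)}=1$. It suffices to estimate the content of $\{|u|>t\}\cap Q_0$
for a cube $Q_0$ of diameter $1/100$ which meets $B_{1/2}$. By Theorem
\ref{thm.known}, $\cE(Q_0)+|u_{Q_0}|\leq C$.

Choose $M\geq2$ with $N_0+1\leq M^{d/2}$, and let $p=5\log_2M$, so that
$M^{10}4^{-p}=1$. Proposition \ref{prop.cubes} gives
$\sum_{Q'}\cE(Q')^p\leq(N_0+1)\cE(Q)^p$. If $\mathcal D_m$ is the family of cubes
obtained from $Q_0$ after $m$ subdivisions, we deduce that
\[
\sum_{Q\in\mathcal D_m}\cE(Q)^p\leq CM^{md/2}.
\]
Let $t\geq1$. Call $Q\in\mathcal D_m$ exceptional if $\cE(Q)^p>t^{2p}M^{-md/4}$.
There are at most $Ct^{-2p}M^{3md/4}$ such cubes in $\mathcal D_m$. Hence the
union $F$ of all exceptional cubes satisfies
\[
\cH^d_\infty(F)\leq Ct^{-2p}\sum_{m\geq0}M^{-md/4}\leq C/t .
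\]
If $x\in Q_0\setminus F$, take nested cubes $Q_m\in\mathcal D_m$ containing $x$.
By the Poincar\'e inequality,
\[
|u(x)-u_{Q_0}|\leq\sum_{m\geq0}|u_{Q_{m+1}}-u_{Q_m}|
\leq C\sum_{m\geq0}\cE(Q_m)^{1/2}\leq Ct .
\]
This proves \eqref{content} for $t\geq C$. For $t\leq C$ it is trivial.

\medskip
\noindent{\it Part (b).} Let $\Sigma=\{x\in\Omega:u^\star(x)=\infty\}$. We first
check that $\Sigma$ is the singular set; for convex $f$ this is contained in
\cite{FF}. Let $m:=u^\star(x_0)<\infty$. Since $u^\star$ is lower semicontinuous
and superharmonic, $\fint_{B_r(x_0)}|u^\star-m|\to0$ as $r\to0$. We apply
\eqref{content}, with $d=1$, to $u_\lambda(x_0+r\,\cdot)-m$. If $r$ is small and
then $\lambda$ is close to $\lambda^\star$, we get
\[
\cH^1_\infty\big(\{u_\lambda>m+1\}\cap B_{r/2}(x_0)\big)<r/4 .
\]
Therefore $u_\lambda\leq m+1$ on $\partial B_\rho(x_0)$ for some
$\rho\in(r/4,r/2)$. We may assume that $\lambda^\star f(m+2)\leq20/r^2$. By the
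maximum principle and induction, the monotone iterates converging to $u_\lambda$
all lie below $m+2-|x-x_0|^2/\rho^2$ in $B_\rho(x_0)$. Thus $u^\star\leq m+2$ in
$B_{r/4}(x_0)$.

In particular, $\Sigma$ is closed in $\Omega$. Let $B_r(y)\subset\Omega$ and let
$K\subset\Sigma\cap B_{r/2}(y)$ be compact. For each $t$, the open sets
$\{u_\lambda>t\}$ increase with $\lambda$ and cover $K$, so one of them contains
$K$. As $\|u_\lambda\|_{L^1}\leq\|u^\star\|_{L^1}$, letting $t\to\infty$ in the
rescaled estimate \eqref{content} gives $\cH^d_\infty(K)=0$ for every $d>0$.
Since $\Sigma$ is a countable union of such sets $K$, the proof is complete.
\end{proof}

Proposition \ref{prop.cubes} rests on two lemmas about the operator
\[
P_yu=\Delta u-4u_{\rho\rho}-\frac{12}\rho\,u_\rho,\qquad\rho=|x-y|,
\]
where subscripts denote derivatives along rays from $y$. With $t=\log\rho$, we
have $\rho^2P_y=\Delta_{S^9}-3\partial_{tt}$, a wave operator. The first lemma
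says that $u$ almost solves $P_yu=0$ at all but a bounded number of scales. We
measure this by the dilation invariant quantity
\[
W(y,r)=\sup\Big\{r^{-4}\int\varphi\,P_yu\,dx:\
\varphi\in C_c^\infty\big(\{r/4<|x-y|<2r\}\big),\ \|\nabla\varphi\|_{L^2}\leq1\Big\}.
\]

\begin{lemma}\label{lem.wave}
If $u$ is a stable solution in $B_4(y)$, then
$\sum_{j\geq0}W(y,2^{-j})^2\leq CE(y,4)$.
\end{lemma}

\begin{proof}
Let $y=0$. Take $\zeta\in C_c^\infty(B_4)$ with $\zeta=1$ in $B_3$, and let
$\xi=\zeta|x|^{-4}\phi_0\in W^{1,2}_0(B_4)$. Identity \eqref{Q.dilation} holds for
$\eta=\zeta|x|^{-4}$, as one sees by truncating $|x|^{-4}$ and using that
$|x|^{-8}$ is locally integrable. In $B_3$ its integrand is
$|x|^{-8}\{(8-8)w^2+(16-16)u_\rho^2\}=0$. Hence $\cQ(\xi)\leq CE(0,4)$.

In $B_3\setminus\{0\}$, since $\phi_0=\rho u_\rho$ and $\Delta\rho^{-4}=-16\rho^{-6}$,
\[
L\xi=2\rho^{-4}\Delta u-8\rho^{-5}\partial_\rho\phi_0-16\rho^{-6}\phi_0
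=2\rho^{-4}P_0u .
\]
Let $\varphi\in C_c^\infty(B_3\setminus\{0\})$. By the Cauchy--Schwarz inequality
for the nonnegative form $\cQ$, and since $f'\geq0$,
\begin{equation}\label{dual}
\Big(2\int|x|^{-4}\varphi\,P_0u\Big)^2\leq\cQ(\xi)\cQ(\varphi)
\leq CE(0,4)\int|\nabla\varphi|^2 .
\end{equation}
Now take any $\varphi_j$ admissible in the definition of $W(0,2^{-j})$, for
$0\leq j\leq m$. Set
\[
a_j=2^{4j}\int\varphi_jP_0u,\qquad\varphi=\sum_{j=0}^ma_j2^{4j}|x|^4\varphi_j .
\]
Then $\int|x|^{-4}\varphi\,P_0u=\sum a_j^2$. The supports have bounded overlap, so
the Poincar\'e inequality gives $\int|\nabla\varphi|^2\leq C\sum a_j^2$. By
\eqref{dual}, $\sum a_j^2\leq CE(0,4)$.
\end{proof}

The second lemma says that, at a scale where $W$ is small, the energy cannot
concentrate at a second point.

\begin{lemma}\label{lem.second.point}
For every $\varepsilon>0$ there is $\kappa\in(0,1)$ such that the following holds.
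Let $u$ be a stable solution in $B_{4r}(y)$ with $E(y,4r)\leq1$ and
$W(y,r)\leq\kappa^5$. Then $E(x,\kappa r)\leq\varepsilon$ whenever
$r/2\leq|x-y|\leq r$.
\end{lemma}

\begin{proof}
We may take $y=0$ and $r=1$. If the statement fails, there are solutions $u_k$
and points $x_k$ contradicting it with $\kappa=1/k$. Let $v_k$ be the function
$u_k(x_k+\cdot/k)$ minus its mean in $B_1$. Then
$\int_{B_1}|\nabla v_k|^2>\varepsilon$. By \eqref{almost.monotone}, for every ball
$B_R(x)\subset\R^{10}$ we have $\int_{B_R(x)}|\nabla v_k|^2\leq4^8C_0R^8$ when $k$
is large. Along a subsequence, $v_k\to v$ weakly in $W^{1,2}_{\rm loc}$ and
strongly in $L^2_{\rm loc}$, and $x_k/|x_k|$ tends to a unit vector $\mathbf e$.
The limit $v$ is superharmonic, has zero mean in $B_1$, and belongs to
${\rm BMO}(\R^{10})$.

Let $\varphi\in C_c^\infty(\R^{10})$. For large $k$, the function
$\varphi(k(\cdot-x_k))$ is supported in $\{1/4<|x|<2\}$. The bound on $W$ then
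gives
\[
\Big|\int\varphi\,P_{-kx_k}v_k\Big|\leq k^4\,k^{-5}\|\nabla\varphi\|_{L^2}\to0 .
\]
The coefficients of $P_{-kx_k}$ converge in $C^\infty_{\rm loc}$ to those of
$\Delta-4\partial_{\mathbf{ee}}$. Hence, in the sense of distributions,
\[
4\,\partial_{\mathbf{ee}}v=\Delta v\leq0 .
\]
Every mollification of $v$ is therefore concave along the lines parallel to
$\mathbf e$. It also grows at most logarithmically, because $v\in{\rm BMO}$. So it
is constant on each of these lines. It follows that
$\Delta v=4\,\partial_{\mathbf{ee}}v=0$, and then $v\equiv0$ by Liouville's theorem.
Now \eqref{energy} gives $\|\nabla v_k\|_{L^2(B_1)}\leq C\|v_k\|_{L^1(B_2)}\to0$,
a contradiction.
\end{proof}

We conclude by counting scales, in the spirit of Cheeger and Naber \cite{CN}.

\begin{proof}[Proof of Proposition \ref{prop.cubes}]
We may assume that $\diam Q=1$ and $\cE(Q)=1$. Let $\kappa$ be given by Lemma
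\ref{lem.second.point} for $\varepsilon=1/(4C_0)$. Call $j\geq0$ \emph{bad} for
$y\in Q$ if $W(y,2^{-j})>\kappa^5$. By Lemma \ref{lem.wave}, each $y$ has at most
$N_1$ bad indices, where $N_1$ is a universal integer.

By \eqref{almost.monotone}, in each $Q'$ with $\cE(Q')>1/4$ we can select a point
$x$ such that $E(x,r)>\varepsilon$ for all $r\in[4/M,4]$. Let $F_0$ be a maximal
subset of the selected points with mutual distances at least $4/(\kappa M)$. A
ball of radius $4/(\kappa M)$ meets at most $C\kappa^{-10}$ cubes $Q'$, so it is
enough to bound the cardinality of $F_0$. Observe that
\begin{equation}\label{bad}
\text{if }x,y\in F_0\text{ and }2^{-j-1}<|x-y|\leq2^{-j},
\text{ then }j\text{ is bad for }y .
\end{equation}
Indeed, $\kappa2^{-j}\geq4/M$, hence $E(x,\kappa2^{-j})>\varepsilon$, and we apply
Lemma \ref{lem.second.point}.

Every finite set $F\subset\R^{10}$ splits into at most $N_2$ subsets of diameter at
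most $\frac18\diam F$, with $N_2$ universal. Suppose that $F_0$ has more than
$N_2^{N_1}$ points. Choosing each time the subset with most points, we obtain
$F_0\supset F_1\supset\dots\supset F_{N_1}$, whose diameters $d_m$ are positive and
satisfy $d_{m+1}\leq d_m/8$. Fix $y\in F_{N_1}$. Each $F_m$ contains a point whose
distance to $y$ lies in $[d_m/2,d_m]$. By \eqref{bad}, these points give $N_1+1$
different bad indices for $y$, which is impossible.
\end{proof}

\section{Endpoint integrability: Proof of Theorem \ref{thm.weak}}\label{sec.weak}

In this section we assume Theorem \ref{thm.balls}. To use it, we bound $u$ and
$\nabla u$ pointwise in terms of $\cA$. Part (a) of the next lemma follows from
Cabr\'e's Hardy inequality on level sets \cite{CabreHardy}; we include the short
argument. Part (b) adapts the iteration of Kilpel\"ainen and Mal\'y \cite{KM}.

\begin{lemma}\label{lem.pointwise}
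Let $n\geq3$, $u\in C^2(\overline{B}_\rho)$, and $\rho_j=2^{-j}\rho$.
\begin{enumerate}
\item[(a)] For $0<\varepsilon<1$, with $C$ depending on $n$ and $\varepsilon$,
\[
|u(0)-u_{B_{\rho/2}}|^2\leq C\rho^{2-n}\int_{B_\rho}w^2
+C\sum_{j\geq0}2^{j\varepsilon}\rho_j^{4-n}\int_{B_{\rho_j}}\cA^2 .
\]
\item[(b)] If $\Delta u\leq0$, then
\[
w(0)^2\leq C\rho^{-n}\int_{B_\rho}w^2
+C\bigg(\sum_{j\geq0}\Big(\rho_j^{2-n}\int_{B_{\rho_j}}\cA^2\Big)^{1/2}\bigg)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, let $\rho=1$.

(a) Take a cutoff $\zeta\in C_c^\infty(B_1)$ equal to $1$ in $B_{1/2}$, and let
$X=\zeta^2|x|^{2-n-\varepsilon}x$. Then
$\dv_TX\geq(1-\varepsilon)\zeta^2|x|^{2-n-\varepsilon}-C$. We integrate
\eqref{divergence}; the origin gives no contribution. This yields
\[
(1-\varepsilon)\int\zeta^2w^2|x|^{2-n-\varepsilon}
\leq\sqrt n\int\zeta^2w\cA\,|x|^{3-n-\varepsilon}+C\int_{B_1}w^2 .
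\]
Using Young's inequality in the first term on the right, we conclude that
\begin{align*}
|u(0)-u_{B_{1/2}}|^2&\leq C\Big(\int_{B_{1/2}}w|x|^{1-n}\Big)^2
\leq C\int_{B_{1/2}}w^2|x|^{2-n-\varepsilon}\\
&\leq C\int_{B_1}\cA^2|x|^{4-n-\varepsilon}+C\int_{B_1}w^2 .
\end{align*}
It remains to split $B_1$ into dyadic annuli.

(b) For $k\geq0$ let $g(t)=(t^2-k)_+$ and $h(t)=g(t)/t$. The function $h$ is
Lipschitz and nondecreasing on $[0,\infty)$, and $0\leq th'\leq g'\leq2t$. By the
inequality in \eqref{divergence} and $\Delta u\leq0$, almost everywhere we have
\[
\dv\big(h(w)\nabla u\big)\leq g'(w)\Delta u+Cw\cA,\qquad
|\nabla g(w)|\leq-g'(w)\Delta u+Cw\cA .
\]
We add these inequalities and integrate against a cutoff $\zeta\geq0$. Since
$|h(w)\nabla u|=g(w)$,
\begin{equation}\label{caccioppoli}
\int\zeta\,|\nabla(w^2-k)_+|\leq\int(w^2-k)_+|\nabla\zeta|+C\int\zeta\,w\cA .
\end{equation}
Let $K\geq1$ be a constant to be chosen. Define $k_0=0$ and
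\[
m_j=\fint_{B_{\rho_j}}(w^2-k_j)_+,\qquad k_{j+1}=k_j+Km_j,\qquad
a_j=\rho_j\fint_{B_{\rho_j}}w\cA .
\]
The set $\{w^2>k_{j+1}\}$ fills at most a fraction $1/K$ of $B_{\rho_j}$. By
H\"older's inequality, the Sobolev inequality in $W^{1,1}$, and
\eqref{caccioppoli},
\[
m_{j+1}\leq CK^{-1/n}\Big(\fint_{B_{\rho_{j+1}}}(w^2-k_j)_+^{\frac n{n-1}}\Big)^{\frac{n-1}n}
\leq CK^{-1/n}(m_j+a_j).
\]
Fix $K$ such that $CK^{-1/n}\leq1/2$. Then
$k_\infty:=K\sum m_j\leq K(2m_0+\sum a_j)$, which is finite since $u\in C^2$.
Moreover, $\fint_{B_{\rho_j}}w^2\leq k_j+m_j\leq k_\infty$ for all $j$. This gives
$w(0)^2\leq k_\infty$, and also
$a_j\leq Ck_\infty^{1/2}\big(\rho_j^{2-n}\int_{B_{\rho_j}}\cA^2\big)^{1/2}$. We
insert the latter in the bound for $k_\infty$ and use Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.weak}]
Assume that $\|u\|_{W^{1,2}(B_1)}=1$. In case (a) let $g=u$ and $\alpha=\sigma$. In
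case (b) let $g=w$ and $\alpha=\sigma+2$. With $\ell$ as in Theorem
\ref{thm.balls}, set $\theta=\ell/(\ell-2\gamma)$. Then
\begin{equation}\label{subcritical}
\theta\alpha<n .
\end{equation}
Indeed, in case (a) this is equivalent to $\ell>\gamma n/(\gamma+2)$. In case (b),
where $\ell=n-4$, it is equivalent to $n>4(\gamma+1)$, which holds for
$\gamma\geq5$. Fix $\varepsilon\in(0,1)$ with $\theta(\alpha+2\varepsilon)<n$.

For $x\in B_{1/2}$ and $r\leq1/4$, let $\cC(x,r)=r^{-2\gamma}\int_{B_r(x)}\cA^2$. We
claim that
\begin{equation}\label{counting}
|\{x\in B_{1/2}:\cC(x,r)>t\}|\leq Ct^{-\theta}r^n\qquad\text{for all }t>0 .
\end{equation}
To see this, take a maximal family of points of this set with mutual distances at
least $2r$. If it has $N$ points, \eqref{balls} gives $Nt\leq CN^{2\gamma/\ell}$,
that is, $N\leq Ct^{-\theta}$. The balls of radius $2r$ around these points cover
the set, and \eqref{counting} follows.

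Let $\rho\in(0,1/4]$ and $x\in B_{1/2}$. By \eqref{morrey},
$r^{2-n}\int_{B_r(x)}w^2\leq Cr^{-\sigma}$ for $r\leq1/2$. Applying the Poincar\'e
inequality at dyadic scales, we also get $|u_{B_{\rho/2}(x)}|\leq C\rho^{-\sigma/2}$.
Hence Lemma \ref{lem.pointwise}, with the Cauchy--Schwarz inequality in case (b),
gives
\[
|g(x)|^2\leq C\rho^{-\alpha}\Big(1+\sum_{j\geq0}2^{j(\alpha+\varepsilon)}\cC(x,2^{-j}\rho)\Big).
\]
Thus $|g(x)|\leq C\rho^{-\alpha/2}$, unless
$\cC(x,2^{-j}\rho)>2^{-j(\alpha+2\varepsilon)}$ for some $j$. By \eqref{counting},
\[
|\{x\in B_{1/2}:|g|>C\rho^{-\alpha/2}\}|
\leq C\rho^n\sum_{j\geq0}2^{j(\theta(\alpha+2\varepsilon)-n)}\leq C\rho^n .
\]
Since $\rho\in(0,1/4]$ is arbitrary, $\|g\|_{L^{2n/\alpha,\infty}(B_{1/2})}\leq C$.
This proves (a) and (b). The last assertion of the theorem follows from
\eqref{energy}, the Poincar\'e inequality, and a covering of $B_{1/2}$ by smaller
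balls.
\end{proof}

\section{Proof of Theorem \ref{thm.balls} in the case when $n\geq26$}\label{sec.large}

We first reduce the theorem, for every $n\geq11$, to the sign of the quantity
$\cV$ in \eqref{def.V}.

\begin{proposition}\label{prop.reduction}
Let $n\geq11$, $\ell>2\gamma$, and $\beta_0\in(0,\gamma)$. Assume that $\cV\geq0$
for all $\beta\in[\beta_0,\gamma]$, whatever the poles, the radii, and the unit
vector $\nu$. Then \eqref{balls} holds, with $C$ depending only on $n$, $\ell$, and
$\beta_0$.
\end{proposition}

\begin{proof}
Let $\Lambda=\sum_ir_i^\ell$ and assume that $\int_{B_1}w^2=1$. Fix a smooth function
$\psi$ such that $\psi(t)=t^{\gamma/\ell}$ for $t\leq1/4$, and such that
$\ell t\psi'(t)/\psi(t)$ takes values in $[\beta_0,\gamma]$ and equals $\beta_0$ for
$t\geq1/2$. Then $\Theta=\psi(U)\leq U^{\gamma/\ell}$ everywhere, and
$\Theta\geq4^{-\gamma/\ell}$ on $\{U\geq1/2\}$.

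Let $\zeta\in C_c^\infty(B_1)$ be a cutoff equal to $1$ in $B_{3/4}$. Inequality
\eqref{poles} holds for this $\zeta$. Indeed, cutting $\zeta$ off at distance
$\varrho$ from the poles adds $O(\varrho^{n-2-2\gamma})$ to the right-hand side. As
the integrand on the left is nonnegative, we can let $\varrho\to0$. On the support
of $\nabla\zeta$ we have $|z_i|\leq4$ and $U\leq4^\ell\Lambda$. Therefore
\begin{equation}\label{level}
\int_{\{U\geq1/2\}}\zeta^2w^2|\bar z|^2\leq C\Lambda^{2\gamma/\ell}.
\end{equation}

Now let $\eta=\zeta\min\{1,(2U-1)_+\}$. This is a Lipschitz function which equals
$1$ on every $B_{r_i}(x_i)$. By \eqref{derivatives},
\[
|\nabla\eta|\leq2\ell\,\zeta|\bar z|\,\mathbf 1_{\{U\geq1/2\}}
+(2U)^{\gamma/\ell}|\nabla\zeta| .
\]
Hence \eqref{balls} follows from \eqref{SZ} and \eqref{level}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.balls} for $n\geq26$]
Here $\gamma\geq5$, and so $s=1$. For $\ell=n-4$ we have $\mu=0$ and
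$\cV=2\gamma^2S_\nu+2S_T\geq0$ for every $\beta$. Thus Proposition
\ref{prop.reduction} applies. The inequality $n-4>\gamma n/(\gamma+2)$ is equivalent
to $\sigma>0$.
\end{proof}

\section{Proof of Theorem \ref{thm.balls} in the general case}\label{sec.general}

If $11\leq n\leq25$, then $s=(\gamma-3)/2<1$ and $\cV$ contains negative terms. We
will absorb them with the help of $\cR$. By Proposition \ref{prop.reduction}, the
next result completes the proof of Theorem \ref{thm.balls}.

\begin{proposition}\label{prop.variance}
Let $11\leq n\leq25$. There exist $\ell>\gamma n/(\gamma+2)$ and
$\beta_0\in(0,\gamma)$, depending only on $n$, such that $\cV\geq0$ for all
$\beta\in[\beta_0,\gamma]$.
\end{proposition}

The only term in $\cV$ which is not visibly quadratic in the $\delta_i$ is $J$. It
is controlled by the following lemma, whose proof is given at the end. We write
$S=S_\nu+S_T=\av{|\delta|^2}$.

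\begin{lemma}\label{lem.planar}
There is a number $Y\leq\min\{S,\ S_c+\av{|e|^2}\}$ such that
\[
J\leq\tfrac74(S_\nu+S_c)+\tfrac12Y .
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop.variance}: The sign of the variance terms}

Set $\tau=s/(1-s)$, so that $\tau/(1+\tau)=s$ and $\tau\geq s+s^2$.

\medskip
\noindent{\it Part 1.}\quad We bound $\cR$ from below. Given a matrix $H$, let
$H_i=H+\frac65\,\delta_i\otimes\nu$. Since $\av\delta=0$, we have
$\sum_i\pi_i|H_i|^2=|H|^2+\frac{36}{25}S$. Moreover, $|H_i|\geq|H_i\omega_i|$ and
\[
H\omega_i+e_i-\tfrac\ell2c_i\delta_i
=H_i\omega_i+e_i-\big(\tfrac\ell2+\tfrac65\big)c_i\delta_i .
\]
We now use that $\tau|X|^2+|X+X'|^2\geq s|X'|^2$ for all vectors $X$ and $X'$, and
that $e_i\cdot\delta_i=0$. This gives
\[
\frac{\cR}{1-s}\geq s\av{|e|^2}+s\big(\tfrac\ell2+\tfrac65\big)^2S_c
-\tfrac{36}{25}\tau S .
\]
Inserting this bound in \eqref{def.V}, we obtain
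\[
\frac{\cV}{1-s}\geq K_1S+K_2S_\nu+K_3S_c+s\av{|e|^2}-bJ,
\]
where
\[
K_1=\mu+\tau\big(2\mu+\tfrac{14}{25}\big),\qquad
K_2=\chi-\mu+2\tau(\ell+2),\qquad
K_3=s\big(\tfrac\ell2+\tfrac65\big)^2-\frac{\chi^2}4 .
\]
Here we have used that $\gamma^2-1-\mu=\ell+2$. By Lemma \ref{lem.planar},
\[
\frac{\cV}{1-s}\geq K_1S-\Big(\frac b2-s\Big)Y
+\Big(K_2-\frac{7b}4\Big)S_\nu+\Big(K_3-s-\frac{7b}4\Big)S_c .
\]
Since $Y\leq S$, we conclude that $\cV\geq0$ provided that
\begin{equation}\label{conditions}
K_1>\frac b2-s>0,\qquad K_2>\frac{7b}4,\qquad K_3>s+\frac{7b}4 .
\end{equation}

\medskip
\noindent{\it Part 2.}\quad The conditions \eqref{conditions} are open in
$(\ell,\beta)$. Hence it suffices to verify them for $\ell=\gamma n/(\gamma+2)$ and
$\beta=\gamma$. Recall that $\sqrt{10}\leq\gamma=3+2s<5$, and let
$\varrho=(\gamma+1)/(\gamma+2)\in(4/5,1)$. From \eqref{parameters},
\[
\chi=2\gamma\varrho s,\qquad\mu=4\varrho s,\qquad
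b=\gamma(\gamma+1)\varrho s=\Big(\gamma^2+\frac\gamma{\gamma+2}\Big)s .
\]
In particular, $b>2s$ and $\frac74b\leq\big(\frac74\gamma^2+\frac54\big)s$.

For the first condition, we use $\frac12\gamma(\gamma+1)=6+7s+2s^2$ and
$\tau\geq s+s^2$ to get
\begin{align*}
\frac1s\Big(K_1+s-\frac b2\Big)
&\geq\frac{39}{25}+\varrho\,(4+8\tau-6-7s-2s^2)\geq\frac{39}{25}-\varrho\,(2-s)\\
&=\frac{39}{25}-\frac{2(4-s^2)}{\gamma+2}\geq\frac{39}{25}-\frac8{\sqrt{10}+2}>0 .
\end{align*}
The last inequality holds because $8/(\sqrt{10}+2)<1.55$.

For the second one, note that $\chi-\mu=2\varrho(\gamma-2)s\geq s$. Since
$s(\ell+2)\geq\mu$, we also have $\tau(\ell+2)\geq s(\ell+2+\mu)=s(\gamma^2-1)$.
Therefore
\[
\frac1s\Big(K_2-\frac{7b}4\Big)\geq2\gamma^2-1-\frac74\gamma^2-\frac54
=\frac{\gamma^2-9}4>0 .
\]

Finally, $\ell/2=\gamma+\chi/2$, $\chi^2/(4s)\leq\gamma\chi/2$, and
$\chi\geq\frac45\gamma(\gamma-3)$. Hence
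\[
\frac{K_3}s\geq\Big(\gamma+\frac65\Big)^2+\Big(\frac\gamma2+\frac65\Big)\chi
\geq\Big(\gamma+\frac65\Big)^2+2\gamma(\gamma-3),
\]
and so
\[
\frac1s\Big(K_3-s-\frac{7b}4\Big)\geq\frac54\gamma^2-\frac{18}5\gamma-\frac{81}{100}.
\]
This polynomial is increasing for $\gamma\geq\sqrt{10}$, and it exceeds $0.3$ at
$\gamma=\sqrt{10}$. This proves \eqref{conditions}. \qed

\subsection{Proof of Lemma \ref{lem.planar}: An inequality in the plane}

Let $\bar c=\bar z_\nu/|\bar z|$, with $\bar c=0$ if $\bar z=0$. Since $\av\delta=0$,
we have $J=\av{I}$, where
\[
I_i=2\,(c_i^2z_i-\bar c^2\bar z)\cdot\delta_i
=2c_i^2|\delta_i|^2+2(c_i^2-\bar c^2)\,\bar z\cdot\delta_i .
\]
Fix $i$ and omit it from the notation. Let $\Pi$ be a two-dimensional subspace
containing $z$ and $\bar z$, and let $\nu'$ be the orthogonal projection of $\nu$
onto $\Pi$. We claim that
\begin{equation}\label{planar}
I\leq\tfrac74\big(\delta_\nu^2+c^2|\delta|^2\big)+\tfrac12|\nu'|^2|\delta|^2
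\qquad\text{and}\qquad|\nu'|^2|\delta|^2\leq c^2|\delta|^2+|e|^2 .
\end{equation}
The lemma then follows by averaging, with $Y=\av{|\nu'|^2|\delta|^2}$.

Replacing $\nu$ by $\nu'$ leaves $c$, $\bar c$, and $\delta_\nu$ unchanged, and
replaces $e$ by its projection onto $\Pi$. All the terms in \eqref{planar} are then
quadratic in $\nu'$. We may therefore assume that $\Pi=\mathbb C$ and
$\nu=\nu'=1$. We may also assume that $\delta\neq0$. Let $\vartheta$,
$\bar\vartheta$, and $\varphi$ be arguments of $z$, $\bar z$, and $\delta$, with
$\bar\vartheta=\pi/2$ if $\bar z=0$. Since
$e=(\nu\otimes\omega-\omega\otimes\nu)\delta$, we have
$|e|=|\sin\vartheta|\,|\delta|$. This proves the second inequality.

The identity $z=\bar z+\delta$ gives
$|\bar z|\sin(\bar\vartheta-\vartheta)=|\delta|\sin(\vartheta-\varphi)$. Also,
$c^2-\bar c^2=\sin(\bar\vartheta-\vartheta)\sin(\bar\vartheta+\vartheta)$. Hence
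\begin{align*}
\frac{2(c^2-\bar c^2)\,\bar z\cdot\delta}{|\delta|^2}
&=2\sin(\vartheta-\varphi)\sin(\vartheta+\bar\vartheta)\cos(\bar\vartheta-\varphi)\\
&=\sin(\vartheta-\varphi)\big\{\sin(\vartheta+\varphi)+\sin(\vartheta+2\bar\vartheta-\varphi)\big\}\\
&\leq\cos^2\varphi-\cos^2\vartheta+|\sin(\vartheta-\varphi)| .
\end{align*}
Thus $I\leq\big(\cos^2\varphi+\cos^2\vartheta+|\sin(\vartheta-\varphi)|\big)|\delta|^2$.
Finally, $|\sin t|+\frac34|\cos t|\leq\frac54$ for all $t$, and
$\cos^2\varphi+\cos^2\vartheta=1+\cos(\vartheta+\varphi)\cos(\vartheta-\varphi)$.
Therefore
\[
|\sin(\vartheta-\varphi)|\leq\tfrac12+\tfrac34\big(1-|\cos(\vartheta-\varphi)|\big)
\leq\tfrac12+\tfrac34\big(\cos^2\varphi+\cos^2\vartheta\big),
\]
which gives the first inequality in \eqref{planar}. \qed

\end{document}
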